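\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{reduction}[thm]{Reduction}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ram}{Ram}

\begin{document}
\title[Lipschitz stratifications of polynomial size]
{Lipschitz stratifications of polynomial size via algebraic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32S60, 14B05, 14P10. Secondary 14Q20, 03C64}

\begin{abstract}
Theorems of Mostowski and Parusi\'nski assert that complex and real
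algebraic sets have Lipschitz stratifications. We prove an effective form
of these theorems. An algebraic set of dimension $m$ and degree $\delta$ in
$n$-space has a Lipschitz stratification for which both the degrees of the
skeleta and the Lipschitz extension constant are at most
\[ (n\delta)^{2^{O(m)}} , \]
whatever the coefficients of its equations. The order of growth of the
exponent is optimal. The skeleta are algebraic, they are defined over the
same field as the given set, and one filtration serves over $\C$ and over
$\R$. The proof rests on a counterpart of Parusi\'nski's ``Key Lemma'' for
arbitrary morphisms, applied to configuration spaces. The same method gives
Lipschitz stratifications of polynomial complexity in every polynomially
bounded sharply o-minimal structure.
\end{abstract}

\maketitle

\section{Introduction}

The finiteness theorems of Mostowski~\cite{M} and Parusi\'nski~\cite{P1}
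for bi-Lipschitz types of singularities come from stratifications of the
following kind. Let $\K$ be $\R$ or $\C$.

\begin{defn}\label{def.lip}
A {\em filtration} of $\K^n$ is a chain of closed sets
$\K^n=X^n\supset\dots\supset X^0\ni0$ such that each
$S^j=X^j\setminus X^{j-1}$ is empty or a $j$-dimensional submanifold over
$\K$, of class at least $C^2$; here $X^{-1}=\emptyset$. The connected
components of the $S^j$ are the {\em strata}. The filtration is
{\em compatible} with a set if that set is a union of strata. A vector
field on a subset of $\K^n$ is {\em stratified} if its value at each point
is tangent to the stratum through that point.

The filtration is {\em $B$-Lipschitz} if, whenever
$X^{j-1}\subset W\subset X^j$, every $L$-Lipschitz stratified vector field
on $W$ extends to a $BL$-Lipschitz stratified vector field on $\K^n$.
\end{defn}

By \cite[Proposition~1.5]{P1}, a filtration which is $B$-Lipschitz for some
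$B$ is a Lipschitz stratification in the sense of Mostowski's original
inequalities. Our main result bounds both the size of such a filtration and
the constant $B$.

\begin{thm}\label{thm.main}
There is an absolute constant $\alpha$ with the following property. Let
$1\le m<n$, and let $Z_1,\dots,Z_p\subset\C^n$ be algebraic sets of
dimension at most $m$ whose degrees add up to at most $\delta$. Put
\[ B=(n\delta)^{\alpha^m} . \]
Then $\C^n$ has a filtration by algebraic sets $X^j$, compatible with every
$Z_i$, with $X^{n-1}=X^m=\{0\}\cup Z_1\cup\dots\cup Z_p$, such that:
\begin{itemize}
\item[(a)] $\deg X^j\le B$ for all $j$;
\item[(b)] the filtration is $B$-Lipschitz;
\item[(c)] if the $Z_i$ are defined over a subfield $F\subset\C$, then so
are the $X^j$;
\item[(d)] if the $Z_i$ are defined over $\R$, then the sets $X^j(\R)$ form
a $B$-Lipschitz filtration of $\R^n$, compatible with every $Z_i(\R)$.
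\end{itemize}
\end{thm}

Taking $Z_i=\{g_i=0\}$ in (d), we stratify every semialgebraic set defined
by sign conditions on the $g_i$. The exponent has the right order of
growth: for $m=4k+1$, the number $\alpha^m$ in (b) cannot be replaced by
anything smaller than $2^k$; see Proposition~\ref{prop.lower}.

\begin{cor}\label{cor}
{\rm(a)} In Theorem~\ref{thm.main}, let $\gamma$ be a $C^1$ path from $a$
to $b$ in a complex or real stratum of dimension $j\ge1$. There is a
homeomorphism $h$ of $\K^n$ with $h(a)=b$, preserving all strata, such that
\[ \log\Lip(h^{\pm1})\le4B^2\int_\gamma\frac{|dx|}{\dist(x,X^{j-1})}\;. \]

{\rm(b)} Let $Z\subset\K^n\times\K^k$ be a constructible
{\rm(}if $\K=\C${\rm)} or semialgebraic {\rm(}if $\K=\R${\rm)} set, defined
by polynomials whose degrees add up to $d$. For fixed $n$ and $k$, the
number of ambient bi-Lipschitz types of the germs $(\K^n,Z_t,0)$,
$t\in\K^k$, is bounded by a polynomial in $d$.
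\end{cor}

Lipschitz stratifications were constructed for complex analytic germs
in~\cite{M}, for semianalytic and subanalytic sets in~\cite{P1,P2}, and in
polynomially bounded o-minimal structures in~\cite{NV,HY}. Halupczok and
Yin~\cite{HY} also show that some constant works uniformly in any given
definable family. Valette~\cite{V} obtains finiteness of bi-Lipschitz types
from triangulations, and an explicit stratification in codimension two is
given in~\cite{PP}. Complexity bounds are known for Whitney
stratifications~\cite{MR}, and polynomial bounds are known for
Parusi\'nski's preparation theorem~\cite{BN,Ca}. For Lipschitz
stratifications we know of no earlier explicit bound, either for the
degrees or for the constant.

The hardest step of \cite{P1} is the ``Key Lemma'', which estimates the
logarithmic differentials of the roots of a polynomial in terms of
symmetric functions. Reichstein and Youssin~\cite{RY} recognized it as a
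statement of algebraic geometry about finite quotient maps. We show that
the entire existence theorem belongs to algebraic geometry, once finite
maps are replaced by arbitrary morphisms. In the following statement,
$\cd(Y)$ is the degree of the conormal variety of $Y$, and $e_1,\dots,e_j$
is the standard basis of $\C^j$.

\begin{thm}\label{thm.key}
Let $Y\subset\C^N$ be an irreducible variety of dimension $q$, and let
$t_1,\dots,t_j$, $f_1,\dots,f_s$ $(j,s\ge1)$ be affine-linear functions.
Assume that $t=(t_1,\dots,t_j)\colon Y\to\C^j$ is dominant and that no
$f_i$ vanishes identically on $Y$. Put
\[ \Theta=306\,(s+2q)^{3q+1}\cd(Y)^3 . \]
There are a hypersurface $\Delta\subset\C^j$, possibly empty, with
$\cd(\Delta)\le\Theta$, and a dense Zariski open set $Y^\circ$ of smooth
points of $Y$, with the following property. If $y\in Y^\circ$ and the disc
$\{t(y)+\tau e_k:|\tau|\le R\}$ misses $\Delta$, then there is $v\in T_yY$
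with
\[ dt(v)=e_k\qquad\text{and}\qquad
\Bigl|\frac{df_i}{f_i}(y,v)\Bigr|\le\frac{\Theta}{R}\quad(i=1,\dots,s). \]
The assignment $(Y,t,f)\mapsto\Delta$ commutes with automorphisms of the
field $\C$.
\end{thm}

We apply this with $Y$ a product of closures of strata, and with the $f_i$
the coordinates of the differences of the points of a configuration. The
result is a Lipschitz stratified vector field on any small finite set, and
an elementary argument passes from finite sets to all of $\K^n$. Neither
resolution of singularities nor any earlier existence theorem for Lipschitz
stratifications is used. The method also applies to transcendental sets.

\begin{thm}\label{thm.omin}
Let $Z_1,\dots,Z_p\subset\R^n$ be definable in a polynomially bounded
structure which is sharply o-minimal in the sense of~\cite{BNZ}. Suppose
that they have format $\mathcal F$ and positive degrees adding up to $D$.
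Then $\R^n$ has a Lipschitz filtration, compatible with every $Z_i$, whose
members have format $O_{\mathcal F}(1)$ and degree
$\operatorname{poly}_{\mathcal F}(D)$.
\end{thm}

This covers, for example, restricted Pfaffian sets. Here we make no claim
about the size of the constant.

\section{Preliminaries}

\subsection*{Notational conventions}
Norms are Euclidean unless indicated otherwise, and the constants implied
in $O(\cdot)$ are absolute. The degree of an algebraic set is the sum of
the degrees of all its irreducible components. Degree is multiplicative for
products, and it does not increase under linear sections, linear preimages
or closures of linear images~\cite{He}.

An $L$-Lipschitz stratified vector field on $\K^n$ has a global flow, which
is $e^{L|T|}$-Lipschitz at time $T$. This flow preserves every stratum.
Indeed, by uniqueness of solutions, a trajectory can leave $S^j$ only by
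reaching $X^{j-1}$, which is invariant by induction on $j$.

For a $j$-element set $I\subset\{1,\dots,n\}$, let $\pi_I\colon\K^n\to\K^I$
be the coordinate projection. Where $\pi_I$ is a local isomorphism on a
$j$-dimensional submanifold $M$, its {\em slopes} are the functions
$\sigma_{li}=\partial x_l/\partial x_i$ on $M$, for $i\in I$ and
$l\notin I$. We call $I$ {\em adapted} at $a\in M$ if its slopes are
defined at $a$ and have absolute value at most $1$ there. By Cramer's rule,
a Pl\"ucker coordinate of $T_aM$ of largest absolute value gives an
adapted~$I$.

\subsection*{Conormal degrees}
For an irreducible variety $V\subset\C^n$, let
$N(V)\subset\C^n\times(\C^n)^*$ be the closure of the conormal bundle of
its smooth locus. It is irreducible of dimension $n$. Put
$\cd(V)=\deg N(V)$. For an arbitrary algebraic set, $\cd$ is the sum of
these numbers over the irreducible components.

\begin{lem}\label{lem.cd}
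Let $V$ and $V'$ be algebraic sets, with $V\subset\C^n$.
\begin{itemize}
\item[(a)] $\deg V\le\cd(V)\le(n\deg V)^{\dim V+1}$.
\item[(b)] $\cd(V\times V')=\cd(V)\cd(V')$.
\item[(c)] $\cd(V\cap L)\le\cd(V)$ for every affine subspace $L$.
\item[(d)] $\cd(\overline{\pi(V)})\le\cd(V)$ for every linear map $\pi$.
\end{itemize}
Consequently $\cd(V\cap\pi^{-1}(V'))\le\cd(V)\cd(V')$.
\end{lem}

\begin{proof}
We may assume that $V$ and $V'$ are irreducible.

(a) The first inequality holds because $V$ is a projection of $N(V)$.
Choose $I$ such that $\pi_I|_V$ is dominant and generically finite. Each
$x_l$, $l\notin I$, satisfies an irreducible equation $F_l(x_I,x_l)=0$ of
degree at most $\deg V$ on $V$, and
$\sigma_{li}=-\partial_iF_l/\partial_lF_l$. Over a dense open subset of
$V$, the variety $N(V)$ is cut out of $V\times(\C^n)^*$ by the $\dim V$
equations $\xi_i+\sum_l\xi_l\sigma_{li}=0$. With denominators cleared,
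these have degree at most $n\deg V$. Now use B\'ezout's inequality.

(b) We have $N(V\times V')=N(V)\times N(V')$.

(c) This is the specialization of conormal varieties; cf.~\cite{S}. It is
enough to treat a hyperplane $L=\{h=0\}$ with $h$ nonconstant on $V$. Let
$N'$ be the closure of
$\{(x,\xi+c\,dh):(x,\xi)\in N(V),\ c\in\C\}$. It is irreducible, of
dimension at most $n+1$ and degree at most $\cd(V)$. Hence $N'\cap\{h=0\}$
has dimension at most $n$ and degree at most $\cd(V)$. It suffices to show
that this set contains $N(Z)$ for each component $Z$ of $V\cap L$.

Let $\nu\colon\tilde V\to V$ be the normalization, and let $\tilde Z$ be a
prime divisor mapping onto $Z$. At a general point of $\tilde Z$ there are
local coordinates $(x_1,x')$ on $\tilde V$ such that $h\circ\nu$ is a power
of $x_1$ and $\nu$ is an immersion on $\tilde Z=\{x_1=0\}$. At a general
nearby point, the annihilator of the vectors
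$\nu_*(\partial/\partial x')$ is the sum of the conormal space of $V$ and
$\C\,dh$. So it lies in $N'$. Letting $x_1\to0$, we obtain
$N(Z)\subset N'$.

(d) The set $\{(x,\eta):(x,\pi^*\eta)\in N(V)\}$ has degree at most
$\cd(V)$. Over a dense open subset of $V$ it is the pull-back of the
conormal bundle of $\overline{\pi(V)}$. So one of its components projects
dominantly to $N(\overline{\pi(V)})$.

Finally, $V\cap\pi^{-1}(V')$ is a projection of a linear section of
$V\times V'$.
\end{proof}

Let $V$ be irreducible of dimension $j$, and let $\pi\colon\C^n\to\C^j$ be
linear. Write $\Ram(V,\pi)$ for the set of points of $V$ at which $V$ is
singular or $\pi|_V$ is not a local isomorphism. It is a proper closed
subset of $V$ if $\pi|_V$ is dominant.

\begin{lem}\label{lem.ram}
$\cd(\Ram(V,\pi))\le\cd(V)^2$.
\end{lem}

\begin{proof}
An injective holomorphic map from a reduced analytic space of pure
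dimension $j$ to $\C^j$ is an open embedding; see~\cite[\S3]{Ch}. So
$x\in\Ram(V,\pi)$ if and only if $\pi|_V$ is injective on no neighborhood
of $x$. Equivalently, $(x,x)$ lies on a component of
$(V\times V)\cap\{\pi x=\pi x'\}$ which is not contained in the diagonal.
Apply parts (b), (c) and (d) of Lemma~\ref{lem.cd}.
\end{proof}

\subsection*{Two consequences of Landau's theorem}
We use Landau's theorem in the following form: if $g$ is holomorphic on the
disc $|\tau|<R$, then its image contains an open disc of radius
$R|g'(0)|/16$; see~\cite{A} for a better constant. The next lemma is
classical; cf.~\cite{Ha}.

\begin{lem}\label{lem.valent}
Let $g$ be holomorphic and nowhere zero on $|\tau|<R$. If $g$ is constant
or takes each value at most $p$ times, then $|g'(0)/g(0)|\le51p/R$.
\end{lem}

\begin{proof}
A disc of radius greater than $\pi p$ contains $p+1$ points which are
congruent modulo $2\pi i$. So the image of $\log g$ contains no such disc,
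and $|g'(0)/g(0)|\le16\pi p/R$.
\end{proof}

Let $\Lambda$ be the set of $w\in(200n^4)^{-1}\mathbb Z[i]$ with $|w|\le2$.
It has $n^{O(1)}$ elements, contains $\pm2$, and is stable under
automorphisms of $\C$.

\begin{lem}\label{lem.lift}
Let $M\ni a$ be a closed analytic submanifold of the open ball
$B(a,\rho)\subset\K^n$, of dimension $j$ over $\K$, with $1\le j<n$. Assume
that each $\pi_I$ is a local isomorphism either everywhere or nowhere on
$M$. In the first case, assume also that every slope of $\pi_I$ which takes
a value in $\Lambda$ is constant.

If $I$ is adapted at $a$ and $k\in I$, then the map
$\tau\mapsto\pi_I(a)+\tau e_k$, for $\tau\in\K$ with
$|\tau|<\rho/(12n^3)$, lifts to a map into $M$ which sends $0$ to $a$.
\end{lem}

\begin{proof}
Suppose $\K=\R$. Along a lift the slopes never reach $\pm2$, so the lift
has speed at most $2n$. Since $M$ is closed in the ball and $\pi_I$ is a
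local isomorphism on it, the lift continues as long as
$|\tau|<\rho/(2n)$.

Suppose $\K=\C$. We use the point-selection argument familiar from
curvature estimates for minimal surfaces. Let $\kappa$ be the norm of the
second fundamental form of $M$. Where $M$ is the graph of a map $g$ with
slopes at most $2$ in absolute value, we have $\|g'\|\le n$, and therefore
\begin{equation}\label{e.curv}
\kappa\le\|g''\|\le(1+n^2)^{3/2}\kappa\le3n^3\kappa .
\end{equation}
Assume that $b\in M$, that $B(b,R)\subset B(a,\rho)$, that
$\kappa\le\kappa_0$ on $M\cap B(b,R)$, and that $I$ is adapted at $b$. Then
$M$ contains a graph through $b$, with slopes at most $3/2$, over the ball
about $\pi_I(b)$ of radius
\begin{equation}\label{e.radius}
r=\min\bigl(R/(4n),\ 1/(6n^3\kappa_0)\bigr).
\end{equation}
Indeed, a graph with slopes at most $2$ over a smaller concentric ball
stays within $R/2$ of $b$. By \eqref{e.curv} its slopes are then at most
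$3/2$, so it can be continued across the boundary.

We claim that $\kappa(b)(\rho'-|b-a|)<1$ whenever $\rho'<\rho$ and
$b\in M\cap B(a,\rho')$. If not, choose $b$ maximizing this expression, and
put $R=(\rho'-|b-a|)/2$. Then $\kappa\le2\kappa(b)$ on $M\cap B(b,R)$, and
\eqref{e.radius} gives $r=1/(12n^3\kappa(b))$ in a chart adapted at $b$. By
\eqref{e.curv}, some slope $\sigma$ has $\|d\sigma\|\ge\kappa(b)/n$ at the
center. Apply Landau's theorem on a suitable complex line. The nonconstant
function $\sigma$ takes all values in a disc of radius $1/(192n^4)$
contained in $\{|w|\le3/2\}$. This disc meets $\Lambda$, a contradiction.

Thus $\kappa\le2/\rho$ on $M\cap B(a,\rho/2)$. Now \eqref{e.radius}, with
$b=a$, gives $r=\rho/(12n^3)$.
\end{proof}

\section{Reduction to finite configurations}\label{sect.red}

In this section we fix a filtration of $\K^n$ with $X^m=X^{n-1}$, where
$1\le m<n$.

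\begin{defn}\label{def.star}
The filtration has {\em property $(*)$ with constant $C\ge1$} if the
following holds for $1\le j\le m$. Let $a\in S^j$ and $v\in T_aS^j$. Let
$A\subset X^m\setminus X^{j-1}$ be a set which contains $a$ and has at most
two points in each $S^e$. Then there is a stratified vector field $\zeta$
on $A$ with
\[ \zeta(a)=v,\qquad\Lip\zeta\le C\,|v|/\dist(a,X^{j-1}) . \]
\end{defn}

This should be compared with the criterion in \cite[Proposition~1.5]{P1},
which involves two points together with the whole of a lower skeleton.
Property $(*)$ involves at most $2m$ points.

For $x\in S^j$, let $P_x$ be the orthogonal projection onto $T_xS^j$. If
$x,x'\in S^j$ and $|x-x'|\le\dist(x,X^{j-1})/2$, then $(*)$ implies
\begin{equation}\label{e.two}
\|P_x-P_{x'}\|\le3C\,|x-x'|/\dist(x,X^{j-1}).
\end{equation}
To see this, apply $(*)$ to $A=\{x,x'\}$, first at $x$ and then at $x'$.
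This bounds $(1-P_{x'})P_x$ and $(1-P_x)P_{x'}$, and
$P_x-P_{x'}=(1-P_{x'})P_x-P_{x'}(1-P_x)$.

\begin{reduction}\label{red}
{\em A filtration having property $(*)$ with constant $C$ is
$(6C)^{m^2}$-Lipschitz.}

\smallskip
By Kirszbraun's theorem, a Lipschitz vector field on any subset of $\K^n$
extends to $\K^n$ with the same constant. Since $S^n$ is open, it is enough
to prove the following for $1\le j\le m$: an $L$-Lipschitz stratified field
$\xi$ on $W$, where $X^{j-1}\subset W\subset X^j$, extends to a
$(6C)^jL$-Lipschitz stratified field on $X^j$.

Extend $\xi$ to an $L$-Lipschitz map on $\K^n$, again denoted by $\xi$. Put
$\xi'=\xi$ on $X^{j-1}$, and $\xi'(x)=P_x\xi(x)$ on $S^j$. Then $\xi'$ is
stratified and agrees with $\xi$ on $W$. We estimate its Lipschitz
constant.

Let $x,x'\in S^j$. For $i<j$ put $\rho_i=\dist(x,X^i)$, and let
$b_i\in X^i$ be a point nearest to $x$. Let $J$ be the set of
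$i\in\{1,\dots,j-1\}$ with $\rho_i<\rho_{i-1}/2$. For $i\in J$ we have
$b_i\in S^i$ and $\dist(b_i,X^{i-1})\ge\rho_{i-1}/2$. Put
\[ A_i=\{x,x'\}\cup\{b_l:l\in J,\ l>i\},\qquad L_i=(6C)^iL . \]
We construct, for $i=0,\dots,j-1$, a stratified field $\eta_i$ on $A_i$
with
\begin{equation}\label{e.eta}
\Lip\eta_i\le L_i,\qquad|\eta_i(x)-\xi(x)|\le L_i\rho_i .
\end{equation}
Since $\xi(b_0)=0$, we may take $\eta_0=0$. If $i\notin J$, we may take
$\eta_i=\eta_{i-1}$. Suppose $i\in J$. The vector
$w=\xi(b_i)-\eta_{i-1}(b_i)$ is tangent to $S^i$, and
\[ |w|\le L\rho_i+L_{i-1}\rho_{i-1}+L_{i-1}\rho_i\le2L_{i-1}\rho_{i-1}. \]
By $(*)$, there is a stratified field $\zeta$ on $A_{i-1}$ with
$\zeta(b_i)=w$ and $\Lip\zeta\le4CL_{i-1}$. The sum $\eta_{i-1}+\zeta$ is
$5CL_{i-1}$-Lipschitz and agrees with $\xi$ at $b_i$. Its restriction
$\eta_i$ to $A_i$ therefore satisfies \eqref{e.eta}.

Write $\eta=\eta_{j-1}$, $L'=L_{j-1}$ and $\rho(x)=\dist(x,X^{j-1})$. Put
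$\epsilon=\xi(x)-\eta(x)$, so that $|\epsilon|\le L'\rho(x)$. As $\eta(x)$
is tangent to $S^j$, we get
\[ |\xi'(x)-\xi(x)|=|(1-P_x)\epsilon|\le L'\rho(x). \]
The bound $|\xi'-\xi|\le L'\rho$ thus holds on all of $X^j$.

Now take any $x,x'\in X^j$. If $|x-x'|\ge\rho(x)/2$, then
$\rho(x)+\rho(x')\le5|x-x'|$, and so $|\xi'(x)-\xi'(x')|\le6L'|x-x'|$.
Otherwise both points lie in $S^j$, and
\[ \xi'(x)-\xi'(x')=P_{x'}\bigl(\xi(x)-\xi(x')\bigr)
+(1-P_{x'})\bigl(\eta(x)-\eta(x')\bigr)+(P_x-P_{x'})\epsilon . \]
By \eqref{e.two}, this has norm at most $(L+L'+3CL')|x-x'|$. In both cases
the constant is at most $6CL'=(6C)^jL$.
\qed
\end{reduction}

\section{A Key Lemma for morphisms}\label{sect.key}

This section proves Theorem~\ref{thm.key}. By duality, the existence of $v$
amounts to a bound on the linear relations between the forms $df_i/f_i$ and
$dt_k$. These relations form an algebraic variety, a relative version of
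the logarithmic conormal variety of \cite{K,G}.

\subsection*{The variety of relations}
Put $r=q-j$. Let $u_1,\dots,u_r$ be the lexicographically first coordinates
on $\C^N$ which complete $t$ to a transcendence basis of $\C(Y)$. Append
the $2r$ functions $u_a$ and $u_a-1$ to the list of the $f_i$, and let
$s'=s+2r$ be its new length. Let $Y^\circ$ be the set of smooth points of
$Y$ at which $(t,u)$ are local coordinates and no $f_i$ vanishes. Define
$W\subset Y^\circ\times\C^{s'}\times\C^j$ as the set of $(y,c,\lambda)$
such that
\begin{equation}\label{e.rel}
\sum_ic_i\frac{df_i}{f_i}=\sum_l\lambda_l\,dt_l\qquad\text{on }T_yY .
\end{equation}
In coordinates, this says that
\begin{equation}\label{e.coord}
\sum_ic_i\frac{\partial\log f_i}{\partial u_a}=0\quad(a=1,\dots,r),\qquad
\lambda_l=\sum_ic_i\frac{\partial\log f_i}{\partial t_l}\quad(l=1,\dots,j).
\end{equation}
The first $r$ equations are linearly independent in $c$, because the $u_a$
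occur among the $f_i$. So $W$ is a vector bundle over $Y^\circ$. It is
irreducible of dimension $h=j+s'$.

\begin{lem}\label{lem.W}
The map $\varphi=(t,c)\colon W\to\C^h$ is dominant, and
$\deg\overline W\le\Theta_0$, where $\Theta_0=(s+2q)^q\cd(Y)$.
\end{lem}

\begin{proof}
Fix $y\in Y^\circ$. Give the appended functions $u_a$ and $u_a-1$ the
coefficients $u_a(y)$ and $1-u_a(y)$, and give all other $f_i$ the
coefficient $0$. The first $r$ equations of \eqref{e.coord} then hold at
$y$. Their Jacobian matrix with respect to $u$ is diagonal, with entries
$1/(u_a(u_a-1))\ne0$. By the implicit function theorem, $\varphi$ is
dominant.

The substitution $c_i=\gamma_if_i(y)$ identifies $W$ with
\[ W'=\Bigl\{(y,\gamma,\lambda):y\in Y^\circ,\
\Bigl(y,\sum\gamma_i\,df_i-\sum\lambda_l\,dt_l\Bigr)\in N(Y)\Bigr\}. \]
This is an open subset of a linear preimage of $N(Y)$, so its closure has
degree at most $\cd(Y)$. An affine-linear equation in $(y,c,\lambda)$
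becomes an equation of bidegree at most $(1,1)$ in $y$ and
$(\gamma,\lambda)$. Let $W''$ be the closure of $W'$ in
$\mathbb P^N\times\mathbb P^h$, and let $H_1,H_2$ be the two hyperplane
classes. By B\'ezout's inequality in the Segre embedding,
\[ \deg\overline W\le(H_1+H_2)^h\cdot W''
=\sum_a\binom ha\,H_1^aH_2^{h-a}\cdot W'' . \]
The intersection numbers on the right vanish for $a>q$. Each of them counts
the points of a linear section of $W'$, and so is at most $\cd(Y)$. Hence
the sum is at most $(h+1)^q\cd(Y)$, and $h+1\le s+2q$.
\end{proof}

It follows that $\C(W)$ is a finite extension of $\C(t,c)$. Moreover, each
of the functions $\lambda_k$ and $f_i$ on $W$ is a root of an irreducible
polynomial in $\C[t,c,z]$ of degree at most $\Theta_0$.

\subsection*{The hypersurface $\Delta$}
Let $\Gamma$ be the closure of the image of $W$ under $(t,c,\lambda)$, and
put $\Gamma_0=\Gamma\cap\{c=0\}\subset\C^j\times\C^j$. These sets are
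invariant under the scaling of $(c,\lambda)$, and so are the components of
$\Gamma_0$. The next lemma adapts an argument of Kashiwara~\cite{K}.

\begin{lem}\label{lem.iso}
The form $\sum\lambda_l\,dt_l$ vanishes on every component $E$ of
$\Gamma_0$.
\end{lem}

\begin{proof}
Blow up $\Gamma$ along $E$ and normalize in $\C(W)$. Some prime divisor
$\tilde E$ on the resulting variety maps onto $E$. At a general point of
$\tilde E$, let $x$ be a local equation for it. There $c_i/x$ is regular,
and $df_i/f_i=n_i\,dx/x+(\text{a regular form})$ for some integer $n_i$. So
the left side of \eqref{e.rel} is a regular form whose pull-back to
$\tilde E$ is zero. The same is then true of the right side.
\end{proof}

Consider those components $E$ of $\Gamma_0$ on which $\lambda\not\equiv0$.
By Lemma~\ref{lem.iso}, none of them dominates $\C^j$. Let $\Delta'$ be the
union of the closures of their projections to $\C^j$, and let $\Delta$ be
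the union of those closures which are hypersurfaces.

Suppose that $E$ dominates a hypersurface $\Delta_1$. Then
$E\subset N(\Delta_1)$ by Lemma~\ref{lem.iso}. Since $E$ is conic and the
conormal spaces of $\Delta_1$ are lines, $E=N(\Delta_1)$. Therefore
\[ \cd(\Delta)\le\deg\Gamma_0\le\Theta_0\le\Theta . \]
The construction of $\Delta$ clearly commutes with automorphisms of $\C$.

Fix $k$, and let $Q(t,c,z)$ be the irreducible polynomial of $\lambda_k$.

\begin{lem}\label{lem.lead}
The leading coefficient of $Q$ with respect to $z$ is a polynomial $D(t)$
in $t$ alone, and its zeros lie in $\Delta$.
\end{lem}

\begin{proof}
Let $g(t)\ne0$ be a polynomial vanishing on $\Delta'$. The ring
$\C[\Gamma][1/g]$ is graded by the degree in $(c,\lambda)$, and each
$\lambda_l$ is nilpotent modulo the ideal $(c)$. So this ring is a finite
module over $\C[t,c][1/g]$. By Gauss's lemma, the leading coefficient of
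$Q$ divides a power of $g$. As $g$ is arbitrary, this coefficient is a
polynomial in $t$ whose zeros lie in $\Delta'$. Its zero set has pure
codimension one, and hence lies in $\Delta$.
\end{proof}

\subsection*{Estimating the roots}

\begin{lem}\label{lem.roots}
If the disc $\{t+\tau e_k:|\tau|\le R\}$ misses $\Delta$, then for every
$c$ all roots of $Q(t,c,\cdot)$ have absolute value at most
$\Theta\|c\|_1/R$.
\end{lem}

\begin{proof}
Choose a polynomial $G(t,c)\ne0$ such that, over $\{G\ne0\}$, the map
$\varphi$ is a finite \'etale covering and every root of $Q(t,c,\cdot)$ is
a value of $\lambda_k$ on the fiber. Let $Q_i(t,c,z)$ be the irreducible
polynomial of $f_i$. Let $H(t,c)$ be the product, over all $i$, of the
leading coefficient, the constant coefficient and the discriminant of $Q_i$
with respect to $z$. Then $H\ne0$ and $\deg H\le2s'\Theta_0^2$.

The hypothesis of the lemma is an open condition on $t$. By
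Lemma~\ref{lem.lead} the roots depend continuously on $(t,c)$, so we may
assume that $G(t,c)H(t,c)\ne0$. Restrict everything to the line
$\tau\mapsto(t+\tau e_k,c)$. Let $\Sigma\subset\C$ be the set of zeros of
$H$ on this line; thus $|\Sigma|+1\le3s'\Theta_0^2$.

Let $\tau_1\notin\Sigma$ be a point at which $G\ne0$, and let $z$ be a root
of $Q$ at $\tau_1$. There is a local holomorphic section
$\tau\mapsto(y(\tau),c,\lambda(\tau))$ of $\varphi$ with
$\lambda_k(\tau_1)=z$. Put $z_i(\tau)=f_i(y(\tau))$. By \eqref{e.rel},
\[ z=\sum_ic_i\,z_i'(\tau_1)/z_i(\tau_1). \]
On any disc about $\tau_1$ which misses $\Sigma$, the roots of $Q_i$ are
simple, finite and nonzero. So $z_i$ extends to such a disc as a
holomorphic function without zeros. If $z_i$ is not constant, it takes each
value at most $\Theta_0$ times, because $\deg Q_i\le\Theta_0$.
Lemma~\ref{lem.valent} now gives
\[ |z|\le51\,\Theta_0\|c\|_1/\dist(\tau_1,\Sigma). \]

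There is a circle $|\tau|=R'$, with $0<R'<R$, whose distance from $\Sigma$
is at least $R/(2(|\Sigma|+1))$. On this circle all roots of $Q$ are
bounded by
\[ \beta=306\,s'\Theta_0^3\|c\|_1/R\le\Theta\|c\|_1/R ; \]
at the finitely many zeros of $G$ this follows by continuity. By
Lemma~\ref{lem.lead}, the power sums $p_\nu$ of the roots are holomorphic
on $|\tau|\le R$. The maximum principle gives
$|p_\nu(0)|\le(\deg Q)\beta^\nu$ for all $\nu$. Hence the roots at $\tau=0$
are bounded by $\beta$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm.key}}
Let $y$, $k$ and $R$ be as in the theorem. Put
$\mathbf b=(\partial\log f_i/\partial t_k)\in\C^{s'}$ and
$\mathbf A=(\partial\log f_i/\partial u_a)$, both evaluated at $y$. The
vectors $v$ with $dt(v)=e_k$ are those of the form
$\partial/\partial t_k+\sum w_a\,\partial/\partial u_a$. For such a vector,
$(df_i(v)/f_i)_i=\mathbf b+\mathbf Aw$. By the duality of $\ell^\infty$ and
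$\ell^1$,
\[ \min_w\|\mathbf b+\mathbf Aw\|_\infty
=\max\{|c\cdot\mathbf b|:\ c\mathbf A=0,\ \|c\|_1\le1\}. \]
If $c\mathbf A=0$, then by \eqref{e.coord} the number $c\cdot\mathbf b$ is
a root of $Q(t(y),c,\cdot)$. So the right side is at most $\Theta/R$, by
Lemma~\ref{lem.roots}.
\qed

\section{Conclusion of the proof}\label{sect.concl}

\subsection*{The skeleta}
Put $X^m=\dots=X^{n-1}=\{0\}\cup Z_1\cup\dots\cup Z_p$. Let $1\le j\le m$,
and suppose that algebraic sets $X^m\supset\dots\supset X^j\ni0$ with
$\dim X^e\le e$ have been constructed. Let $\cV_e$ be the set of
$e$-dimensional irreducible components of $X^e$.

Let $\Pi$ be the set of linear maps $\C^n\to\C^j$ which consists of the
$\pi_I$, with $|I|=j$, and of the maps obtained from $\pi_I$ by replacing
one coordinate $x_i$ with $x_l-wx_i$, where $l\notin I$ and $w\in\Lambda$.

Fix $V\in\cV_j$ and $I$ such that $\pi_I|_V$ is dominant. Consider all
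products
\begin{equation}\label{e.Y}
Y=V\times V_1\times\dots\times V_r,\qquad r\ge1,\quad
V_b\in\cV_j\cup\dots\cup\cV_m ,
\end{equation}
in which the dimensions of the factors are nondecreasing and no dimension
occurs more than twice. Write a point of $Y$ as $(y_0,\dots,y_r)$. Apply
Theorem~\ref{thm.key} to $Y$ with $t=\pi_I(y_0)$. As the $f_i$, take those
coordinates of the differences $y_b-y_{b'}$, $b<b'$, which do not vanish
identically on $Y$. Let $\Delta_{V,I}\subset\C^I$ be the union of the
resulting hypersurfaces over all $Y$.

For $k\in I$, let $\Delta_{V,I}^k$ be the Zariski closure of the set of
midpoints of pairs of points of $\Delta_{V,I}$ which differ at most in the
$k$th coordinate. It contains $\Delta_{V,I}$. It is a proper subset of
$\C^I$, since a general line parallel to $e_k$ meets $\Delta_{V,I}$ in a
finite set. These midpoints are needed only for the real case.

Define $X^{j-1}$ as the union of the following sets:
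\begin{itemize}
\item[(i)] the origin, and the components of $X^j$ of dimension less than
$j$;
\item[(ii)] $V\cap V'$ for distinct $V,V'\in\cV_j$, and $V\cap Z_i$ for
$V\in\cV_j$ with $V\not\subset Z_i$;
\item[(iii)] $\Ram(V,\pi)$ for $V\in\cV_j$ and $\pi\in\Pi$ with $\pi|_V$
dominant;
\item[(iv)] $V\cap\pi_I^{-1}(\Delta_{V,I}^k)$ for all $V$, $I$ and $k$ as
above.
\end{itemize}
Then $X^{j-1}\subset X^j$ and $\dim X^{j-1}<j$. The set $S^j$ is the
disjoint union of the smooth varieties $V\setminus X^{j-1}$, $V\in\cV_j$.
Each of these is contained in $Z_i$ or disjoint from it. So downward
induction on $j$ produces a filtration compatible with the $Z_i$.

The construction commutes with automorphisms of $\C$. If the $Z_i$ are
defined over $F$, then each $X^j$ is stable under
$\operatorname{Aut}(\C/F)$, and so is defined over $F$. When $F=\R$, the
real points of the $X^j$ form a filtration of $\R^n$ compatible with the
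$Z_i(\R)$.

\subsection*{Degrees}

\begin{lem}\label{lem.deg}
There is a number $\Xi\le(n\delta)^{2^{O(m)}}$ which bounds $n$, every
$\cd(X^j)$, and every constant $\Theta$ occurring in the construction.
\end{lem}

\begin{proof}
Put $\Xi_j=(n\delta)^{m^2}\prod_{e=j}^m(1+\cd(X^e))$. By
Lemma~\ref{lem.cd}(a), we have $\sum\cd(Z_i)\le(n\delta)^{m+1}$, and so
$\Xi_m\le(n\delta)^{O(m^2)}$.

Consider the step from $j$ to $j-1$. Since $|\Pi|\le n^{O(m)}$,
Lemmas~\ref{lem.cd} and~\ref{lem.ram} show that the sets (i), (ii) and
(iii) have total conormal degree at most $\Xi_j^{O(1)}$. By
Lemma~\ref{lem.cd}(b), the sum of $\cd(Y)$ over all products \eqref{e.Y} is
at most $\Xi_j^2$. For each product we have $q\le2m^2$ and $s\le2nm^2$, so
that $\Theta\le n^{O(m^2)}\cd(Y)^3$. Thus the sum of all the $\Theta$ at
this step is at most $\Xi_j^{O(1)}$.

The set $\Delta_{V,I}^k$ is the closure of a linear image of a linear
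section of $\Delta_{V,I}\times\Delta_{V,I}$. So
$\cd(\Delta_{V,I}^k)\le\cd(\Delta_{V,I})^2$, and the sets (iv) also have
total conormal degree at most $\Xi_j^{O(1)}$.

Hence $\Xi_{j-1}\le\Xi_j^{O(1)}$. The lemma follows after $m$ steps.
\end{proof}

\subsection*{Property $(*)$}
Let $\K=\C$, or let $\K=\R$ with the $Z_i$ defined over $\R$.

\begin{prop}\label{prop.star}
The filtration $(X^j(\K))$ has property $(*)$ with constant $13n^4\Xi$.
\end{prop}

\begin{proof}
Let $a\in S^j(\K)$, and let $V\in\cV_j$ be the component containing $a$.
Put $\rho=\dist(a,X^{j-1}(\K))$. If $\K=\R$, then $V$ is stable under
conjugation, being the only component of $X^j$ through a real point.

The set $M=V(\K)\cap B(a,\rho)$ is a closed submanifold of the ball, and it
satisfies the hypotheses of Lemma~\ref{lem.lift}. Indeed, by (iii), each
$\pi\in\Pi$ is a local isomorphism either everywhere or nowhere on
$V\setminus X^{j-1}$. Also, replacing $x_i$ with $x_l-wx_i$ multiplies the
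Jacobian of $\pi_I$ by $\sigma_{li}-w$.

Choose $I$ adapted at $a$. Let $k\in I$, and put $R=\rho/(13n^3)$. By
Lemma~\ref{lem.lift} and (iv),
\[ \pi_I(a)+\tau e_k\notin\Delta_{V,I}^k\qquad
\text{for }\tau\in\K,\ |\tau|\le R . \]
It follows that
\begin{equation}\label{e.disc}
\pi_I(a)+\tau e_k\notin\Delta_{V,I}\qquad
\text{for }\tau\in\C,\ |\tau|\le R .
\end{equation}
This is clear if $\K=\C$. If $\K=\R$, then $\Delta_{V,I}$ is stable under
conjugation. So if $\tau$ violated \eqref{e.disc}, then so would
$\bar\tau$, and $\operatorname{Re}\tau$ would give a point of
$\Delta_{V,I}^k$.

Now let $A=\{a_0,\dots,a_r\}$ be as in Definition~\ref{def.star}, with
$a_0=a$. We may assume that $r\ge1$ and that the points are listed by
nondecreasing dimension of their strata. Then $(a_0,\dots,a_r)$ is a smooth
point of one of the products \eqref{e.Y}. Approximate it by points
$y\in Y^\circ$. When $y$ is close enough, \eqref{e.disc} still holds with
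$y_0$ in place of $a$. Theorem~\ref{thm.key} then provides a tangent vector
$(v_0,\dots,v_r)$ at $y$ with
\[ \pi_I(v_0)=e_k,\qquad|v_b-v_{b'}|\le(\Xi/R)\,|y_b-y_{b'}| . \]
The inequality holds coordinate by coordinate. For a coordinate of
$y_b-y_{b'}$ which vanishes identically on $Y$, both sides are zero.

Since $\pi_I|_V$ is a local isomorphism at $a$, the vectors $v_0$ remain
bounded as $y$ tends to $(a_0,\dots,a_r)$. Hence so do all the $v_b$. Pass
to a limit, and take real parts if $\K=\R$. We obtain a stratified field
$\zeta_k$ on $A$ with $\pi_I(\zeta_k(a))=e_k$ and $\Lip\zeta_k\le\Xi/R$.

Given a tangent vector $v$ at $a$, write $\pi_I(v)=\sum c_ke_k$. Then
$\zeta=\sum c_k\zeta_k$ satisfies $\zeta(a)=v$ and
$\Lip\zeta\le n|v|\,\Xi/R=13n^4\Xi\,|v|/\rho$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm.main}}
Compatibility and part (c) were established with the construction. Part (a)
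follows from Lemmas~\ref{lem.deg} and~\ref{lem.cd}(a). By
Proposition~\ref{prop.star} and Reduction~\ref{red}, the complex and real
filtrations are $(78n^4\Xi)^{m^2}$-Lipschitz. By Lemma~\ref{lem.deg}, this
number is at most $(n\delta)^{\alpha^m}$ for a suitable absolute constant
$\alpha$. This proves (b) and (d).
\qed

\section{Complements}

\subsection*{The exponent is doubly exponential}
The following example uses one relation twice in order to square a degree,
a device which goes back to Davenport and Heintz~\cite{DH}.

\begin{prop}\label{prop.lower}
Let $d\ge2$ and $k\ge0$. There is a family of hypersurfaces in $\K^{4k+2}$,
with degrees adding up to at most $d+9k+1$, such that every $B$-Lipschitz
filtration compatible with them has $B\ge d^{2^k}$.
\end{prop}

\begin{proof}
Call a set {\em derived} from a family if it is obtained from the members
of the family by intersections, differences and Euclidean closures. We
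construct a family $\cH_k$ in $\K^{4k+2}$, of total degree at most $d+9k$,
together with a derived curve $\Gamma_k=\{\gamma(u):u\in\K\}$. One
coordinate of $\gamma(u)$, also denoted by $u$, is the parameter. Another,
denoted by $v$, equals $u^D$, where $D=d^{2^k}$. The remaining coordinates
are zero or are powers $u^e$ with $e\ge2$.

Start with $\cH_0=\{\{v=u^d\}\}$. Given $\cH_k$, use coordinates
$(\epsilon,w,x,y,z)$ with $w\in\K^{4k+2}$. Let $\cH_{k+1}$ consist of the
hypersurfaces $\epsilon^{\deg g}g(w/\epsilon)=0$ for $\{g=0\}\in\cH_k$, the
hyperplane $E=\{\epsilon=0\}$, and the four quadrics
\[ w_u=\epsilon x,\quad w_v=\epsilon y;\qquad
w_u=\epsilon y,\quad w_v=\epsilon z . \]
Off $E$, the substitution $w\mapsto w/\epsilon$ is a homeomorphism, so the
set $\{\epsilon\ne0,\ w/\epsilon\in\Gamma_k\}$ is derived from $\cH_{k+1}$.
Intersect it with the first two quadrics, take the closure, and intersect
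with $E$. The result is $\{\epsilon=0,\ w=0,\ y=x^D\}$. The last two
quadrics similarly give $\{\epsilon=0,\ w=0,\ z=y^D\}$. The intersection of
these two sets is the required curve $\Gamma_{k+1}$, with $u=x$ and $v=z$.

Add the hyperplane $\{v=0\}$ to $\cH_k$, and take a compatible
$B$-Lipschitz filtration. Flows of Lipschitz stratified fields preserve
every derived set. Every tangent vector to a stratum is a value of such a
field, so $\Gamma_k\subset X^1$. For small $u\ne0$, the point $a=\gamma(u)$
therefore lies in $S^1$, and $\dist(a,X^0)=|a|=(1+o(1))|u|$.

Extend the field which equals $\gamma'(u)$ at $a$ and vanishes on $X^0$.
The extension has Lipschitz constant at most $(B+o(1))/|u|$, and its
$v$-component vanishes on $\{v=0\}$. Comparing $a$ with its projection to
this hyperplane gives $D|u|^{D-1}\le(B+o(1))|u|^{D-1}$. Hence $B\ge D$.
\end{proof}

\subsection*{Proof of Corollary~\ref{cor}}
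(a) Extending from $X^{j-1}\cup\{a\}$ shows that a $B$-Lipschitz filtration
has property $(*)$ with constant $B$. By \eqref{e.two}, a geodesic of the
stratum has curvature at most $3B/\rho$, where $\rho$ is the distance to
$X^{j-1}$.

Take a geodesic arc of small length $\ell$ near $\gamma$. Its unit tangent
field, extended by zero on $X^{j-1}$, is $(3B+o(1))/\rho$-Lipschitz. Extend
this field to $\K^n$. The flow at time $\ell$ carries one end of the arc to
the other, and its bi-Lipschitz constant is at most
$\exp((3B^2+o(1))\ell/\rho)$. Compose these maps along a sufficiently fine
geodesic polygon inscribed in $\gamma$.

(b) Let $T\subset\C^k$ be an algebraic set of dimension $e$, defined over
$\K$, whose degree is bounded by a polynomial in $d$. We bound the number
of types over $T(\K)$ by induction on $e$. The case $e=0$ is clear, and the
case $T=\C^k$ is the assertion to be proved.

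Apply Theorem~\ref{thm.main} to the zero sets of the polynomials defining
$Z$, to $\{0\}\times T$, and, if $T\ne\C^k$, to $\C^n\times T$. The set
$T'=\{t\in T:(0,t)\in X^{e-1}\}$ has smaller dimension and polynomially
bounded degree, so the induction hypothesis applies to it. By the
Milnor--Thom bound, $(T\setminus T')(\K)$ has polynomially many connected
components. It remains to see that the type is locally constant on this
set. This is Mostowski's isotopy argument, which we recall.

The set $S=\{0\}\times(T\setminus T')(\K)$ is a union of $e$-dimensional
strata. Near $(0,t_0)\in S$, choose real linear functions $\theta_a$ of $t$
which are local coordinates on $S$. Cut off the coordinate vector fields on
$S$, and extend them to Lipschitz stratified fields $\xi_b$ on $\K^{n+k}$.
The matrix $(d\theta_a(\xi_b))$ is Lipschitz and equals the identity at
$(0,t_0)$. After multiplying by its inverse and cutting off again, we may
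assume that it is the identity near that point. The flows of the $\xi_b$
preserve $Z$, $S$ and $\K^n\times T(\K)$, and locally they translate the
coordinates $\theta_a$. So they identify the germs $(\K^n,Z_t,0)$ for all
$t\in T(\K)$ near $t_0$.
\qed

\subsection*{Proof of Theorem~\ref{thm.omin}}
We use the basic facts on o-minimal structures from~\cite{D}. The case
$n=1$ is trivial, so put $m=n-1\ge1$. Let $X^m$ be the union of the origin
and the boundaries of the $Z_i$. Suppose that closed definable sets
$X^m\supset\dots\supset X^j\ni0$ have been constructed, with $j\ge1$ and
$\dim X^e\le e$.

Let $U$ be the set of points near which $X^j$ is a $j$-dimensional $C^2$
submanifold and each $Z_i\cap X^j$ is either empty or all of $X^j$. Then
$U$ is open in $X^j$, and $\dim(X^j\setminus U)<j$. Let $U_I\subset U$ be
the open subset on which the slopes of $\pi_I$ are defined and less than
$2$ in absolute value.

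Fix $I$ and $k\in I$. Consider tuples $(a_0,\dots,a_r)$ of distinct points
of $U\cup S^{j+1}\cup\dots\cup S^m$, with $1\le r<2m$ and $a_0\in U_I$.
Define the {\em cost} of such a tuple as the least value of
\[ \max_{b\ne b'}|v_b-v_{b'}|/|a_b-a_{b'}| , \]
taken over all vectors $v_b$ tangent to these manifolds at $a_b$ with
$\pi_I(v_0)=e_k$. Let $\mu(t)\in[0,\infty]$ be the supremum of the costs of
all tuples with $\pi_I(a_0)=t$, where $\sup\emptyset=0$. The function $\mu$
is definable. The role of Theorem~\ref{thm.key} is played by the following
claim.

\smallskip
{\em There is a number $A$ such that no open segment parallel to $e_k$, of
any length $\ell$, has $\mu>A/\ell$ at all of its points.}
\smallskip

Suppose not. By definable choice we can select, definably in $A$, such a
segment, and over each of its points a tuple of cost greater than $A/\ell$.
Let $\phi$ range over the coordinates of the differences $a_b-a_{b'}$,
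viewed as functions on the segment. By o-minimality there is an $N$,
independent of $A$, and a subsegment of length $\ell/N$ with the following
properties. On it the tuple has constant length, each of its points moves
in a $C^1$ way in a single one of the manifolds, and all the functions
$\phi$ and $|\phi'|-(A/\ell)|\phi|$ have constant sign.

The velocity of the tuple is an admissible choice of the $v_b$. So some
$\phi$ satisfies $|\phi'|>(A/\ell)|\phi|$ on the subsegment. This $\phi$ is
not identically zero, and hence has no zeros there. Its values at the two
trisection points differ by a factor of at least $e^{A/(3N)}$. By definable
choice, we have produced a definable function of $A$ with exponential
growth. This contradicts polynomial boundedness and proves the claim.

In particular, $\mu$ is not identically infinite on any such segment. Let
$\Delta_{I,k}$ be the set of points $t$ such that, on the line
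$t+\R e_k$, there is no neighborhood of $t$ on which $\mu$ is finite and
either constant or strictly monotone. By the monotonicity theorem,
$\Delta_{I,k}$ meets each of these lines in a finite set. So it has
dimension less than $j$. If the segment $\{t+\tau e_k:|\tau|<R\}$ misses
$\Delta_{I,k}$, then $\mu$ is monotone on it. Thus $\mu\ge\mu(t)$ on one of
its halves, and the claim gives $\mu(t)\le A/R$.

Let $X^{j-1}$ be the closure of the union of the origin, $X^j\setminus U$,
the boundaries of the $U_I$ in $U$, and the sets
$U_I\cap\pi_I^{-1}(\Delta_{I,k})$. It has dimension less than $j$, and the
resulting filtration is compatible with the $Z_i$.

Let $a\in S^j$ and $\rho=\dist(a,X^{j-1})$, and let $I$ be adapted at $a$.
The stratum through $a$ lies in $U_I$. As in the real case of
Lemma~\ref{lem.lift}, the segment $\{\pi_I(a)+\tau e_k:|\tau|<\rho/(2n)\}$
lifts to this stratum. It therefore misses $\Delta_{I,k}$, and
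$\mu(\pi_I(a))\le2nA/\rho$. Taking linear combinations over $k\in I$ gives
property $(*)$. By Reduction~\ref{red}, the filtration is Lipschitz.

Finally, $X^{j-1}$ is defined from $X^j,\dots,X^m$ and the $Z_i$ by a
first-order formula with $O_n(1)$ variables and $O_n(p)$ atoms. The
constant $A$ does not appear in this formula. In a sharply o-minimal
structure, a formula of bounded format and polynomially bounded degree
defines a set of bounded format and polynomially bounded
degree~\cite[\S1]{BNZ}. There are fewer than $n$ steps, so the theorem
follows.
\qed

\smallskip
Sharpness was used only in the last paragraph. The rest of the argument is
thus also a short proof of the existence theorem of \cite{NV,HY} over the
real field.

\end{document}
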